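\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\heading}[1]{\medskip\noindent{\bf #1.\ }}

\begin{document}

\title{Fast Graph Reconstruction Using a Distance Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A connected graph has $n$ known vertices and unknown edges, and an oracle
reports the distance between any two vertices. For graphs of bounded degree,
Mathieu and Zhou showed in 2013 that $\tilde O(n^{3/2})$ queries suffice in
expectation to find all the edges, and it has been an open problem to lower
the exponent. We lower it to $6/5+o(1)$. We also give a deterministic algorithm
that makes $n^{1+o(1)}\min\{D,\sqrt n\}$ queries, where $D$ is the diameter.
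This determines the optimal exponent for graphs of diameter $n^{o(1)}$,
including all bounded-degree expanders. Both algorithms shrink
the universe, as does witness extraction. They maintain a family of sets that
covers the edges, and use this family to explore the graph cheaply while
building the next, finer one.
\end{abstract}

\section{Introduction}

Many networks can be probed but not inspected. One knows the nodes and can
measure how many hops separate two of them, and the task is to {\em reconstruct}
the links from as few measurements as possible.

For networks of bounded degree, {\em checking} a proposed answer is known to be
cheap: $n^{1+o(1)}$ measurements suffice~\cite{KMZ18}. Equally few suffice to
find the answer if each measurement returns a shortest path~\cite{KMZ18}.
A distance, however, only says that a path exists, and shows none of its edges.
With distances alone, the best general bound known to us is the
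$\tilde O(n^{3/2})$ of Mathieu and Zhou~\cite{MZ13,KMZ18}. Whether the exponent
can be lowered, ideally to $1$, is the main question left open by this line of
work.

Throughout, $G=(V,E)$ is a connected, undirected, unweighted graph with
$n\geq 3$ vertices, maximum degree at most $\Delta\geq 2$, and diameter $D$.
The algorithm is given $V$ and $\Delta$, and must output $E$.
\begin{description}
\item[Distance oracle]
On a query $(u,v)$, the oracle returns the number $d(u,v)$ of edges on a
shortest path between $u$ and $v$.
\end{description}
We count queries only. The remaining computation in our algorithms takes
polynomial time per query.

The paper has three parts. (a)~We reduce reconstruction to a sequence of local
searches in the unknown graph, whose steps get cheaper as the sequence
proceeds. (b)~We carry out these searches deterministically, which is nearly
optimal when the diameter is small. (c)~We shorten long searches by sampling
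and by remembering what earlier searches found.

As a baseline, the neighbors of one vertex can be extracted by querying it
against all the others, and doing so for every vertex takes $\binom n2$
queries. Without a degree bound, $\Omega(n^2)$ queries are
necessary~\cite{RS07}. With one, the best known lower bound is
$\Omega(n\log n)$, and it holds already for trees~\cite{BG23}.

\heading{Our Results on Reconstruction}
Let
\[
\eta=\exp\Bigl(c\sqrt{\ln n\cdot\ln(\Delta\ln n)}\Bigr),
\]
where $c$ is a sufficiently large absolute constant. We have $\eta=n^{o(1)}$
whenever $\Delta=n^{o(1)}$. Neither of the following algorithms needs to know
$D$.

\begin{theorem}[Deterministic Reconstruction]
\label{thm:det}
There is a deterministic algorithm that finds $E$ with at most
$\eta\cdot n\cdot\min\{D,n^{1/2}\}$ distance queries.
\end{theorem}

We know of no earlier deterministic algorithm that is subquadratic on all
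graphs of bounded degree. Randomization improves the exponent for large
diameters, and it puts only the number of queries at risk.

\begin{theorem}[Las Vegas Reconstruction]
\label{thm:lv}
There is a randomized algorithm that always outputs $E$ and makes at most
$\eta\cdot n\cdot\min\{D,n^{1/5}\}$ distance queries in expectation.
In particular, every graph of bounded degree can be reconstructed with
$n^{6/5+o(1)}$ expected queries.
\end{theorem}

\heading{An Application: Expanders}
Suppose that every set $S$ of at most $n/2$ vertices has at least $\alpha|S|$
neighbors outside $S$, where $0<\alpha\leq 1$. Then $D=O(\alpha^{-1}\log n)$.
If $\Delta$ and $1/\alpha$ are $n^{o(1)}$, Theorem~\ref{thm:det} reconstructs
the graph with $n^{1+o(1)}$ queries. A near-linear bound was known for
{\em random} regular graphs~\cite{MZ23}. Ours holds for every expander.

\heading{Witnesses and Edges}
Our method resembles the witness extraction scheme of Bj\"orklund, Kaski, and
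Kowalik~\cite{BKK14}, which builds on the bisecting algorithm of Du andHwang~\cite{DH93}. It keeps a queue of sets that are guaranteed to contain a
witness, and refines them level by level. Its expensive subroutine runs on the
current universe, and so gets cheaper as the universe shrinks. Errors of a
randomized subroutine cost only time, because the outcome can be checked.

We treat the edges as witnesses and keep a family of sets, each of size at most
$s$, such that every edge lies inside one of them. To refine a set we need a
vertex whose distances to the members of the set are sufficiently varied.
Such a vertex may be rare, and may lie far outside the set. We walk to it
through the unknown graph. The expensive subroutine here is extracting the
neighbors of the current vertex, and the family we already have lowers its cost
from $n$ to about $s$ queries. There are about $n/s$ sets, so one step for each
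of them costs about $n$ queries in total, at every level.

\heading{Related and Previous Work}
Reyzin and Srivastava~\cite{RS07} studied the problem for general graphs.
The closest work to ours is that of Kannan, Mathieu, and
Zhou~\cite{MZ13,KMZ18}. Their reconstruction algorithm covers the edges by
enlarged Voronoi cells, with centers chosen as by Thorup and Zwick~\cite{TZ01},
and searches each cell exhaustively. It uses the vertices within distance two
of each center, as we do. Their bound for verification applies such a
decomposition recursively, trading the number of levels against the overlap
between cells. That recursion relies on knowing a candidate graph. Our
contribution is to find suitable centers without one. Near-linear
reconstruction was also known for outerplanar and chordal graphs~\cite{KMZ18},
and for graphs of bounded treelength~\cite{BG24}.

We borrow several further ideas. Covering by balls of moderate growth goes back
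to Awerbuch and Peleg~\cite{AP90}, and controlling overlap by reweighting
follows Chazelle and Welzl~\cite{CW89}. Starting a descent from the best of
many samples is due to Aldous~\cite{Ald83}. Lemma~\ref{lem:search}(c) uses the
girth argument for greedy spanners~\cite{ADDJS93}. Splitting by sampled
descendant counts, as in Section~\ref{sec:bisect}, has been used to reconstruct
directed trees~\cite{WH19}.

\heading{What Remains Open}
We do not obtain a near-linear bound for all graphs of bounded degree. When the
diameter is polynomial in $n$, the optimal exponent is only confined to the
interval $[1,6/5]$. For small diameter, we do not know whether $\eta$ can be
replaced by a polylogarithmic factor.

\section{Reconstructing a Graph Deterministically}
\label{sec:det}

This section proves Theorem~\ref{thm:det}. We first give a refinement procedure
that must be supplied with suitable balls (Algorithm~\ref{alg:main} and
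Lemma~\ref{lem:cover}). We then locate such balls at the local minima of a
function on $V$ (Lemma~\ref{lem:local}), and count the queries needed to reach
a local minimum (Lemma~\ref{lem:detcost}).

Write $B(w,R)=\{x\in V:d(w,x)\leq R\}$, and put
\[
\lambda=\Delta^2+1,\qquad
\kappa=1+\Delta+(8\lambda+1)\ln n,\qquad
b=\bigl\lceil\exp\sqrt{\ln n\cdot\ln\kappa}\,\bigr\rceil .
\]
Note that $|B(w,2)|\leq\lambda$ for every $w$. The notation $O^*(\cdot)$ hides a
factor $b^{O(1)}$, which is at most $\eta$ if $c$ is large enough. If
$\kappa>n$, then $b>n$, and querying all pairs proves both theorems. We
therefore assume $\kappa\leq n$. This gives $\kappa\leq b$, so that $\Delta$,
$\lambda$, and $\log n$ are all $O^*(1)$.

A list $\U$ of subsets of $V$ is a {\em cover} if the two ends of every edge
lie in a common member. Its {\em width} is the largest size of a member. Its
{\em overlap} is the largest number of members that contain any one vertex.

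Algorithm~\ref{alg:main} starts from the cover $\{V\}$ and repeatedly divides
the width by $b$, until it is comparable to a parameter $s_0\geq 1$. To refine
a member $U$, it keeps the set $X\subseteq U$ of vertices not yet dealt with,
and a weight $\omega(x)\geq 1$ for each of them. The weight of a set is the sum
of the weights of its elements, and we abbreviate
\[
\omega(w,R)=\omega\bigl(X\cap B(w,R)\bigr).
\]
Let $M$ be the target width. A pair $(w,R)$, with $w\in V$ and $R\geq 0$ an
integer, is {\em good} if
\[
\omega(w,R)\geq\frac{M}{4\lambda},
\qquad\text{and either}\quad R=0\quad\text{or}\quad\omega(w,R+1)\leq M .
\]
The center $w$ is not required to lie in $U$. We call an iteration of the outer
loop a {\em level}, and an iteration of the innermost loop a {\em round}.

\begin{algorithm}[t]
\caption{\textsc{Reconstruct}$(s_0)$}
\label{alg:main}
\small
$\U\leftarrow\{V\}$ and $s\leftarrow n$\;
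\While{$s>b(\Delta+1)s_0$}{
  $M\leftarrow s/b$, and let $\U'$ be an empty list\;
  \ForEach{$U\in\U$}{
    $X\leftarrow U$, and $\omega(x)\leftarrow 1$ for all $x\in X$\;
    \While{$\omega(X)>M$}{
      Find a good pair $(w,R)$ and the distances from $w$ to $X$\;
      Append $X\cap B(w,R+1)$ to $\U'$\;
      \If{$R\geq 1$}{
        Multiply $\omega(x)$ by $1+\frac{1}{8\lambda}$ for each $x\in X$ with $d(w,x)=R+1$\;
      }
      $X\leftarrow X\setminus B(w,R)$\;
    }
    Append $X$ to $\U'$\;
  }
  $\U\leftarrow\U'$ and $s\leftarrow M$\;
}
Query every pair that lies in a common member of $\U$\;
\Return{the queried pairs at distance $1$}
\end{algorithm}

\begin{lemma}
\label{lem:cover}
Whichever good pairs are used, $\U$ is always a cover of width at most $s$ and
overlap at most $b$. There are $O^*(1)$ levels, and each has $O^*(n/s)$ rounds.
The final stage makes $O^*(ns_0)$ queries and returns $E$.
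\end{lemma}

\begin{proof}
Consider the refinement of one member $U$. A round removes weight at least
$M/(4\lambda)$ from $X$. It adds weight only if $R\geq 1$, and then adds at most
$\omega(w,R+1)/(8\lambda)\leq M/(8\lambda)$. So $\omega(X)$ falls by at least
$M/(8\lambda)$ per round. Consequently there are at most $8\lambda|U|/M$ rounds
for $U$, and $\omega(X)\leq|U|$ between rounds.

Every appended set has at most $M$ elements. Indeed, it either has weight at
most $M$, or comes from a round with $R=0$ and has at most $\Delta+1\leq M$
elements.

Let $uv$ be an edge inside $U$. If neither end is ever removed, both lie in the
last set appended. Otherwise consider the first round that removes an end, say
$u$. Then $u\in B(w,R)$ and $v\in B(w,R+1)$, and both are in $X$ at the start of
the round. So the set appended in this round contains both.

Next we count the appended sets that contain a given $x\in U$. One of them is
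appended when $x$ is removed, or at the end if $x$ is never removed. All others
come from rounds with $d(w,x)=R+1$. If $R=0$, then $w$ is a neighbor of $x$, and
$w\in X$ because $\omega(w,0)>0$. The round removes $w$, so this happens at most
$\Delta$ times. If $R\geq 1$, the weight of $x$ is multiplied by
$1+1/(8\lambda)$. The weight never exceeds $n$, so this happens at most
$(8\lambda+1)\ln n$ times. Altogether $x$ lies in at most $\kappa$ of the sets.

Thus a level turns a cover of width at most $s$ into a cover of width at most
$s/b$, and multiplies the overlap by at most $\kappa$. Each level starts with
$s>b$, so the number $t$ of levels satisfies
$t\leq\ln n/\ln b\leq\sqrt{\ln n/\ln\kappa}$. The overlap is therefore at most
$\kappa^t\leq b$ throughout. It follows that $\sum_{U\in\U}|U|\leq bn$. Hence a
level has at most $8\lambda bn/M=O^*(n/s)$ rounds, and the final stage makes at
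most $bn\cdot b(\Delta+1)s_0$ queries. It finds every edge because $\U$ is a
cover.
\end{proof}

We now turn to finding a good pair in a given round. Let $f$ be a function from
$V$ to the nonnegative integers. We say that $f$ is {\em Lipschitz} if
$|f(u)-f(v)|\leq d(u,v)$ for all $u,v$. A vertex $w$ is a {\em local minimum} if
$f(w)\leq f(y)$ for all $y\in B(w,2)$. We call $f$ {\em faithful} if, for every
$w\in V$,
\begin{enumerate}
\item[(i)] $\omega(w,f(w))\geq M/(4\lambda)$, and
\item[(ii)] $f(w)\leq R$ for every integer $R$ with $\omega(w,R)\geq M/\lambda$.
\end{enumerate}

\begin{lemma}
\label{lem:local}
If $f$ is faithful and $w$ is a local minimum, then $(w,f(w))$ is good.
\end{lemma}

\begin{proof}
Put $R=f(w)$. By (i), the pair can fail to be good only if $R\geq 1$ and
$\omega(w,R+1)>M$. Suppose that this is the case. For any $x\in B(w,R+1)$,
follow a shortest path from $w$ to $x$ for $\min\{2,d(w,x)\}$ edges. This
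reaches a vertex within distance $R-1$ of $x$. Hence
\[
B(w,R+1)\subseteq\bigcup_{y\in B(w,2)}B(y,R-1).
\]
The union has at most $\lambda$ terms, so some $y\in B(w,2)$ has
$\omega(y,R-1)>M/\lambda$. By (ii) we get $f(y)\leq R-1<f(w)$, a contradiction.
\end{proof}

A {\em step} from $w$ lists $B(w,2)$ and evaluates $f$ on it. It then either
reports that $w$ is a local minimum, or moves to a vertex of $B(w,2)$ with a
smaller value. This is where the current cover pays off. The neighbors of any
vertex $v\in V$ lie in the members of $\U$ that contain $v$, so they can be
listed with at most $bs$ queries. A step therefore takes at most
$(\Delta+1)bs$ queries and $\lambda$ evaluations of $f$. If one evaluation costs
$O^*(s)$ queries, so does one step.

To limit the number of steps we start from a net. Fix a vertex $r$ and query the
{\em depth} $\ell(x)=d(r,x)$ of every vertex $x$. A set $P\subseteq V$ is
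{\em rooted}, with {\em apex} $a(P)\in P$, if every $x\in P$ is joined to $a(P)$
by a path inside $P$ along which the depth falls by one at each edge. The set
$V$ is rooted with apex $r$.

For a rooted set $P$ and an integer $\rho\geq 1$, group the vertices of $P$ by
their depth modulo $\rho$. Let $N_\rho(P)$ consist of the apex and a smallest of
these $\rho$ groups, which may be empty. No further queries are needed to find
it. Following the path from $x$ to the apex shows that
\begin{equation}
\label{eq:net}
|N_\rho(P)|\leq |P|/\rho+1,
\quad\text{and every $x\in P$ is within distance $\rho-1$ of $N_\rho(P)$.}
\end{equation}

\begin{lemma}
\label{lem:detcost}
For any integer $\rho\geq 1$, Algorithm~\ref{alg:main} with $s_0=1$ can be
implemented deterministically with $O^*\bigl(n|N_\rho(V)|+n\rho\bigr)$ queries.
\end{lemma}

\begin{proof}
At the outset, query every vertex of $N_\rho(V)$ against all of $V$. In each
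round, let $f(w)$ be the least $R$ with $\omega(w,R)\geq M/\lambda$. It exists
because $\omega(X)>M$ and $G$ is connected. This function is faithful, and it is
Lipschitz because $B(u,R)\subseteq B(v,R+d(u,v))$. One evaluation costs
$|X|\leq s$ queries, and gives the distances from the evaluated vertex to $X$.

The values of $f$ on $N_\rho(V)$ are already known. Start from a vertex of
$N_\rho(V)$ with the least value. By \eqref{eq:net}, this value is at most
$\min_V f+\rho-1$. Each move lowers the value, so a local minimum is reported
within $\rho$ steps. By Lemma~\ref{lem:local} it gives a good pair. A round thus
costs $O^*(\rho s)$ queries, and by Lemma~\ref{lem:cover} all rounds together
cost $O^*(n\rho)$.
\end{proof}

Let $e\leq D$ be the largest depth. If $e\leq n^{1/2}$, take $\rho=e+2$. Then no
vertex has depth $e+1$ modulo $\rho$, so $N_\rho(V)=\{r\}$ and the cost is
$O^*(ne)$. Otherwise take $\rho=\lceil n^{1/2}\rceil$, for a cost of
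$O^*(n^{3/2})$. With these choices, Lemmas~\ref{lem:cover}
and~\ref{lem:detcost} give Theorem~\ref{thm:det}.

\section{Reconstructing a Graph Using Randomization}
\label{sec:lv}

This section proves Theorem~\ref{thm:lv}. If $e\leq n^{1/5}$, the algorithm
above with $\rho=e+2$ already meets the bound. Otherwise we run
Algorithm~\ref{alg:main} with $s_0=n^{1/5}$, and must show that it can be
implemented with $O^*(n^{6/5})$ expected queries. Note that $s\geq n^{1/5}$ at
every level.

We make two changes to the way good pairs are found. We replace $f$ by a
sampled version that is much cheaper to evaluate (Lemma~\ref{lem:sample}). We
also let the search skip over regions that earlier searches have connected
(Algorithm~\ref{alg:search} and Lemma~\ref{lem:search}).

For the first change, consider a round and put
\[
K=\biggl\lceil\frac{12\lambda\,\omega(X)\ln(8n)}{M}\biggr\rceil,
\qquad
z=\frac{KM}{\lambda\,\omega(X)} .
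\]
Draw $K$ vertices independently from $X$, with probabilities proportional to
their weights. Let $f(w)$ be the least $R$ such that $B(w,R)$ contains at least
$z/2$ of the draws, counted with multiplicity. It exists because $z\leq K$.

\begin{lemma}
\label{lem:sample}
The function $f$ is always Lipschitz, and one evaluation costs $O^*(1)$ queries.
With probability at least $3/4$ it is faithful.
\end{lemma}

\begin{proof}
The Lipschitz property again follows from $B(u,R)\subseteq B(v,R+d(u,v))$. An
evaluation costs $K$ queries, and $K=O^*(1)$ since $\omega(X)\leq s=bM$.

Fix $w$. Take the least $R$ with $\omega(w,R)\geq M/\lambda$. The expected
number of draws in $B(w,R)$ is at least $z$. By the Chernoff bound, it has fewer
than $z/2$ draws with probability at most $\exp(-z/8)$. Unless this happens,
(ii) holds at $w$. Next take the largest $R$ with $\omega(w,R)<M/(4\lambda)$, if
there is one. The expected number of draws in $B(w,R)$ is at most $z/4$, so it
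has at least $z/2$ draws with probability at most $\exp(-z/12)$. Unless this
happens, (i) holds at $w$. Since $z\geq 12\ln(8n)$, these at most $2n$ events
have total probability at most $1/4$.
\end{proof}

A {\em trial} draws such an $f$, finds a local minimum $w$, and queries $w$
against $X$ to check whether $(w,f(w))$ is good. In each round we repeat trials
until the check succeeds. By Lemmas~\ref{lem:local} and~\ref{lem:sample}, a
trial succeeds with probability at least $3/4$, whatever happened before it.
Only good pairs are ever used, so the output is always correct.

For the second change we need a partition of $V$ into small connected sets.
Put $\tau=\lceil 4n^{1/5}\rceil$. Our assumption $\kappa\leq n$ implies
$\tau<n$. The next lemma is proved in Section~\ref{sec:bisect}.

\begin{lemma}
\label{lem:pieces}
With $O(\Delta^2n\log^2 n)$ expected queries we can partition $V$ into
$m\leq 16\Delta n/\tau$ rooted sets of size at most $\tau$, and find their
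apexes.
\end{lemma}

We compute this partition once and call its sets {\em pieces}. Every vertex is
within distance $\tau-1$ of the apex of its piece.

We also keep a graph $H$ whose vertices are the pieces. It starts with no edges
and persists through all trials, rounds, and levels. Two pieces will be joined
only if they contain vertices at distance at most $2$ in $G$. Consequently
\begin{equation}
\label{eq:apex}
d\bigl(a(P),a(Q)\bigr)\leq 2\tau\qquad\text{for every edge $PQ$ of $H$.}
\end{equation}

At a level with width bound $s$, put
\[
g=2\lceil\log_2 n\rceil,\qquad
q=\lceil s\,n^{1/5}\rceil,\qquad
\rho=\lceil n^{3/5}/s^2\rceil .
\]
Each trial finds its local minimum by Algorithm~\ref{alg:search}. As soon as any
step reports a local minimum, the call ends and returns that vertex.

\begin{algorithm}[t]
\caption{\textsc{FindMinimum}$(f)$}
\label{alg:search}
\small
Evaluate $f$ at the apexes of $q$ independent, uniformly random pieces\;
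Let $w$ be one of these apexes with the least value, and $f_0\leftarrow f(w)$\;
Take $(2g+3)\tau$ steps, updating $w$\label{line:warm}\;
$Z\leftarrow\emptyset$\;
\While{true}{
  Add the piece that contains $w$ to $Z$ and to an empty queue\label{line:start}\;
  \While{the queue is not empty}{
    Remove a piece $P$ from the queue, and evaluate $f$ on $N_\rho(P)$\;
    \If{$f(a(P))<f_0-2\tau$}{
      Add each $H$-neighbor of $P$ that is not in $Z$ to $Z$ and to the queue\;
    }
  }
  Move $w$ to a vertex of least value among $w$ and the vertices just evaluated\label{line:jump}\;
  Take steps, updating $w$, until $w$ lies in a piece outside $Z$\label{line:walk}\;
  Join in $H$ the pieces that contain the last two positions of $w$\label{line:edge}\;
}
\end{algorithm}

We call an iteration of its outer loop a {\em phase}. A piece $P$ is {\em low}
in a call if $f(a(P))<f_0$, and {\em deep} if $f(a(P))<f_0-2\tau$. The value
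$f(w)$ never increases during a call, so after line~\ref{line:warm} we always
have
\begin{equation}
\label{eq:depth}
f(w)\leq f_0-(2g+3)\tau .
\end{equation}
The point of the algorithm is that a phase is short, and that every completed
phase adds an edge to a graph that can never have many edges.

\begin{lemma}
\label{lem:search}
The following hold whenever the functions passed to Algorithm~\ref{alg:search}
are Lipschitz.
\begin{enumerate}
\item[(a)] Every piece in $Z$ is low, and a call has at most as many phases as
low pieces. The expected number of low pieces in a call is at most $m/q$.
\item[(b)] A phase takes at most $\rho$ steps.
\item[(c)] The graph $H$ always has fewer than $2m$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The piece added in line~\ref{line:start} is low by \eqref{eq:depth}. Any
other piece in $Z$ is an $H$-neighbor of a deep piece, and is low by
\eqref{eq:apex}. Each phase begins by adding a new piece to $Z$, which bounds
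the number of phases. Now sort the pieces by the value at their apex. If at
least $j$ pieces are low, then none of the $q$ random pieces is among the first
$j$. So the expected number of low pieces is at most
$\sum_{j=1}^m(1-j/m)^q\leq m/q$.

(b) After line~\ref{line:jump}, the value $f(w)$ is at most the value at any
vertex of $N_\rho(P)$, for any $P\in Z$. This includes the pieces added in
earlier phases. By \eqref{eq:net}, $f(w)$ therefore exceeds the minimum of $f$
over the pieces in $Z$ by at most $\rho-1$. Each move lowers $f(w)$, so within
$\rho$ steps the call ends or $w$ leaves these pieces.

(c) Whenever line~\ref{line:jump} is reached, all $H$-neighbors of the deep
pieces in $Z$ are in $Z$. For pieces added in the current phase, the inner loop
ensures this. For older pieces it held in the previous phase. Since then $H$ has
gained just one edge, and both its ends are now in $Z$.

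After line~\ref{line:jump}, the vertex $w$ lies in a piece of $Z$. So the last
step in line~\ref{line:walk} moves from a vertex $x$ in some $P\in Z$ to a
vertex in some $Q\notin Z$. By \eqref{eq:apex} and \eqref{eq:depth}, every piece
$P'$ within distance $g$ of $P$ in $H$ satisfies
\[
f(a(P'))\leq f(x)+(\tau-1)+2\tau g<f_0-2\tau ,
\]
and so is deep. By induction on the distance from $P$, all these pieces are in
$Z$. Thus $P$ and $Q$ are at distance more than $g$ in $H$ just before
line~\ref{line:edge} joins them. It follows that $H$ never has a cycle of length
at most $g$.

Suppose that $H$ had at least $2m$ edges. Repeatedly deleting vertices of degree
at most $2$ would leave a nonempty subgraph of minimum degree at least $3$. As
this subgraph has no cycle of length at most $g$, a ball of radius $g/2$ in it
would contain more than $2^{g/2}\geq n\geq m$ vertices. This is impossible.
\end{proof}

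\begin{lemma}
\label{lem:lvcost}
Each level makes $O^*(n^{6/5})$ queries in expectation.
\end{lemma}

\begin{proof}
Let $S$ be the number of trials in the level. Let $L$ be the number of low
pieces, and $\Phi$ the number of phases, both summed over these trials. By
Lemma~\ref{lem:cover}, there are $O^*(n/s)$ rounds, and each takes at most $4/3$
trials in expectation. So $\Ex[S]=O^*(n/s)$. The expectation bound in
Lemma~\ref{lem:search}(a) holds conditionally on everything that precedes the
call, including the choice of $f$. Since $m=O^*(n^{4/5})$, we get
\[
\Ex[L]\leq\frac mq\,\Ex[S]=O^*\bigl(n^{8/5}/s^2\bigr).
\]
An evaluation of $f$ costs $O^*(1)$ queries and a step costs $O^*(s)$. We divide
the queries into three groups.

First, a trial makes $q$ initial evaluations, takes at most $(2g+3)\tau$ steps
in line~\ref{line:warm}, and uses at most $s$ queries for the final check.
These cost $O^*(s\,n^{1/5})$ per trial, and $O^*(n^{6/5})$ in expectation over
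the level.

Second, a trial evaluates $f$ on the net of each piece in $Z$, once per piece.
These pieces are low. By \eqref{eq:net}, each net has at most
$\tau/\rho+1=O(s^2n^{-2/5}+1)$ vertices. The expected cost is
\[
O^*\Bigl(\frac{n^{8/5}}{s^2}\bigl(s^2n^{-2/5}+1\bigr)\Bigr)=O^*(n^{6/5}),
\]
where we used $s\geq n^{1/5}$.

Third, the steps in line~\ref{line:walk} cost $O^*(\Phi\rho s)$, by
Lemma~\ref{lem:search}(b). Suppose that $s\geq n^{2/5}$. Then $\rho=1$, and
$\Phi\leq L$ by Lemma~\ref{lem:search}(a). The expected cost is
$O^*(n^{8/5}/s)=O^*(n^{6/5})$.

Suppose instead that $s<n^{2/5}$. Every phase other than the last of its call
adds an edge to $H$, so $\Phi\leq S+2m$ by Lemma~\ref{lem:search}(c). Since
$s\geq n^{1/5}$, this gives $\Ex[\Phi]=O^*(n^{4/5})$. Also
$\rho s\leq n^{3/5}/s+s\leq 2n^{2/5}$. The expected cost is again
$O^*(n^{6/5})$.
\end{proof}

There are $O^*(1)$ levels, and the final stage of Algorithm~\ref{alg:main} costs
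$O^*(ns_0)=O^*(n^{6/5})$ queries. Theorem~\ref{thm:lv} thus follows from
Lemmas~\ref{lem:cover}, \ref{lem:pieces}, and~\ref{lem:lvcost}.

\section{Extracting Connected Pieces by Bisecting}
\label{sec:bisect}

It remains to prove Lemma~\ref{lem:pieces}. We bisect $V$ repeatedly, using a
yes/no test that keeps both parts connected although none of their edges is
known.

Write $u\preceq x$ if $\ell(u)+d(u,x)=\ell(x)$, that is, if $u$ lies on a
shortest path from $r$ to $x$. One query decides whether $u\preceq x$. By the
triangle inequality, $\preceq$ is a partial order. Moreover, if $u\preceq x$,
then every $y$ on a shortest path from $u$ to $x$ satisfies
$u\preceq y\preceq x$.

Call $P\subseteq V$ a {\em cone} with apex $a\in P$ if every $x\in P$ satisfies
$a\preceq x$, and every $y$ with $a\preceq y\preceq x$ for some $x\in P$ belongs
to $P$. A cone contains all shortest paths from its apex to its members, and so
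is rooted. The set $V$ is a cone with apex $r$.

For a cone $P$ and $w\in P$, put $P_w=\{x\in P:w\preceq x\}$. If $w\neq a$, then
transitivity shows that $P_w$ is a cone with apex $w$, and that $P\setminus P_w$
is a cone with apex $a$.

\begin{proof}[Proof of Lemma~\ref{lem:pieces}]
Keep a queue of cones, initially containing $V$. A cone of size at most $\tau$
is declared a piece. A larger cone $P$ is split into $P_w$ and $P\setminus P_w$,
for a vertex $w$ chosen as follows. Write $\varphi(w)=|P_w|/|P|$.

We claim that some $w\in P$ has $1/(4\Delta)\leq\varphi(w)\leq 1/2$. Let
$u\in P$ have the largest depth subject to $\varphi(u)>1/2$. Such a vertex
exists, since the apex qualifies. Every $x\in P_u\setminus\{u\}$ lies in $P_w$,
where $w$ is the second vertex of a shortest path from $u$ to $x$. This $w$
belongs to $P$ and has larger depth than $u$, so $\varphi(w)\leq 1/2$. There are
at most $\Delta$ such vertices $w$. As $|P|>\tau\geq 4$, one of them has
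$|P_w|\geq(|P|/2-1)/\Delta\geq|P|/(4\Delta)$. This proves the claim.

Draw $k=\lceil 48\Delta\ln(16n)\rceil$ independent uniform vertices of $P$, and
query each against all of $P$. Let $\hat\varphi(w)$ be the fraction of the draws
that lie in $P_w$. If some $w$ has $1/(8\Delta)\leq\hat\varphi(w)\leq 5/8$,
compute $P_w$ for one such $w$ with $|P|$ further queries. Accept it if
$1/(16\Delta)\leq\varphi(w)\leq 3/4$. If no vertex is accepted, try again.

For a fixed $w$, the Chernoff and Hoeffding bounds give
\begin{align*}
\Pr[\hat\varphi(w)<1/(8\Delta)]&\leq\exp(-k/(32\Delta))
  &&\text{if }\varphi(w)\geq 1/(4\Delta),\\
\Pr[\hat\varphi(w)\geq 1/(8\Delta)]&\leq\exp(-k/(48\Delta))
  &&\text{if }\varphi(w)<1/(16\Delta),\\
\Pr[|\hat\varphi(w)-\varphi(w)|\geq 1/8]&\leq 2\exp(-k/32)
  &&\text{always.}
\end{align*}
With probability at least $1-3/16$, none of these events occurs for any
$w\in P$. In that case the vertex from the claim is eligible, and any eligible
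vertex is accepted. So splitting $P$ costs $O(|P|\Delta\log n)$ queries in
expectation.

An accepted $w$ is not the apex, because $\varphi(w)<1$. Both parts are
therefore cones, and each has size between $|P|/(16\Delta)$ and
$(1-1/(16\Delta))|P|$. Hence every vertex lies in $O(\Delta\log n)$ cones that
are split, and the expected total cost is $O(\Delta^2n\log^2n)$. Finally, since
$n>\tau$, every piece arises from splitting a cone of size more than $\tau$.
It thus has more than $\tau/(16\Delta)$ vertices, and $m\leq 16\Delta n/\tau$.
\end{proof}

\end{document}
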